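# Partial regularity for the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous plurisubharmonic solution of $\det(u_{j\bar k})=f$, with $f$ smooth and positive, is smooth outside a closed set of Lebesgue measure zero. No boundary condition or modulus of continuity is assumed. The same holds for all complex Hessian equations. The main step is an Alexandrov theorem: a continuous plurisubharmonic function with Monge–Ampère density $f\in L^p$, $p>1$, is twice differentiable almost everywhere on $\{f>0\}$.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be open, $n\ge2$, and $1\le m\le n$. Put $\beta=dd^c|z|^2$, with $d^c$ normalized so that $\beta^n$ is Lebesgue measure. For a continuous $m$-subharmonic ($m$-sh) function $u$, write
$$H_m(u)=(dd^cu)^m\wedge\beta^{n-m}.$$
For $m=n$, the $m$-sh functions are the plurisubharmonic ones and $H_n$ is the Monge–Ampère operator of Bedford and Taylor [BT].

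Continuous solutions of $H_n(u)=\beta^n$ need not be smooth [Bl1, He]. He's example is $n^{2/n}|z_1|^{2/n}(1+|z_2|^2+\dots+|z_n|^2)$. The partial regularity problem asks whether every continuous solution is smooth outside a closed null set. We prove that it is.

### Previous results

Partial regularity is known for the corresponding real equations.

* Mooney [M] proved that the singular set of a convex solution of $\det D^2u=1$ in $\mathbb R^N$ is $\mathcal H^{N-1}$-null.
* Chaudhuri and Trudinger [CT] proved that $k$-convex functions are twice differentiable a.e. when $k>N/2$.
* Shankar and Yuan [SY] adapted that argument to solutions of the real $\sigma_2$ equation, and Fan [F] to all real $\sigma_k$ equations. Savin's theorem [Sa] then gives regularity outside a closed null set.

These proofs rely on convexity or on an interior Hölder or gradient estimate. The complex Monge–Ampère equation has no such estimate. J. Wang and W. Wang found continuous solutions that are not Dini continuous [WW1], and recently a locally bounded solution that is discontinuous almost everywhere [WW2].

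The known interior regularity theorems in the complex case need additional hypotheses. Examples are:

* $u\in W^{2,p}$ with $p>n(m-1)$ [BD, DK];
* closeness to a model solution [Sa, CX];
* a convexity-type condition [CHS] or a quadratic lower bound [HS].

To our knowledge, no partial regularity theorem for general continuous solutions was known for any $m\ge2$, even for $\det(u_{j\bar k})=1$ in $\mathbb C^2$.

### New results

We say that $u$ is *twice differentiable* at $x$ if $u(z)=P(z)+o(|z-x|^2)$ for a real polynomial $P$ of degree at most two.

**Theorem A.** *Let $f:\Omega\times\mathbb R\to(0,\infty)$ be locally $C^\alpha$, $0<\alpha<1$. Let $u$ be a continuous $m$-sh solution of*
$$H_m(u)=f(z,u)\,\beta^n\quad\text{in }\Omega .$$
*Then the set $\Sigma$ where $u$ is not twice differentiable is closed in $\Omega$ and has Lebesgue measure zero, and $u\in C^{2,\alpha}_{\rm loc}(\Omega\setminus\Sigma)$. If $f$ is smooth, then $u\in C^\infty(\Omega\setminus\Sigma)$.*

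**Theorem B.** *Let $u$ be continuous and $m$-sh in $\Omega$, with $H_m(u)=f\beta^n$ and $f\in L^p_{\rm loc}(\Omega)$ for some $p>n/m$. Then at almost every point of $\{f>0\}$, $u$ is twice differentiable and satisfies the equation pointwise.*

For the Monge–Ampère equation, Theorem B fails without continuity, on the set $\{f=0\}$, and for $p=1$; see Section 7.

Theorem A applies to the Bedford–Taylor solution of the Dirichlet problem with arbitrary continuous boundary data and smooth positive density. Błocki asked whether the solution with zero boundary values in a bounded hyperconvex domain is smooth [DGZ, §3.5]. Theorem A shows that it is smooth outside a closed null set.

### Method

We use the idea of Chaudhuri and Trudinger. First obtain a second-order expansion in the mean from the fact that second derivatives are measures. Then make it pointwise, by showing that an error of order $r^2$ at one point forces such an error on a fixed fraction of a ball of radius $r$.

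In [CT] the second step is a Hölder estimate. We use Kołodziej's $L^\infty$ estimate instead. This controls only those dips of $u$ that are compactly contained in a ball, whereas the dips of singular solutions can run along complex curves to the boundary. To overcome this, we construct a $C^{1,1}$ strictly $m$-sh function $\varphi$ that lies below $u$ on a sphere and agrees with $u$ on a set of positive measure. A positive maximum of $\varphi-u$ would produce a compactly contained dip, which the expansion in the mean excludes. Hence $\varphi$ touches $u$ from below on a set of positive measure.

## 2. Results used

For a Hermitian matrix, let $\sigma_j$ be the $j$th elementary symmetric function of the eigenvalues, normalized by $\sigma_j(I)=1$. Let $\Gamma_m=\{\sigma_1,\dots,\sigma_m>0\}$. This cone is convex, and $\sigma_m^{1/m}$ is superadditive on $\overline\Gamma_m$ by Gårding's inequality.

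A $C^2$ function is $m$-sh if $(u_{j\bar k})\in\overline\Gamma_m$, and then $H_m(u)=\sigma_m(u_{j\bar k})\beta^n$. A subharmonic function is $m$-sh if its mollifications are. This class is a convex cone. It is closed under the usual gluing by maxima and under regularized suprema of families locally bounded above.

We write $|E|$ for Lebesgue measure and $D^2$ for the real Hessian.

**(T1) Wedge products** [BT, Bl2]. Let $u_1,\dots,u_j$ be continuous and $m$-sh. If $j\le m$, then $dd^cu_1\wedge\dots\wedge dd^cu_j\wedge\beta^{n-j}$ is a positive Radon measure. If $j\le m-1$, then $dd^cu_1\wedge\dots\wedge dd^cu_j\wedge\beta^{n-j-1}$ is a closed positive current. These products are symmetric, additive in each factor, and weakly continuous under locally uniform convergence. In particular, by mollification, $H_m(u)=\sigma_m(u_{j\bar k})\beta^n$ for $m$-sh $u\in C^{1,1}$.

**(T2) Comparison** [BT, Bl2]. Let $D$ be bounded and open, and let $w,\psi\in C(\overline D)$ be $m$-sh in $D$. If $\psi\le w$ on $\partial D$ and $H_m(\psi)\ge H_m(w)$, then $\psi\le w$ in $D$.

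**(T3) Dirichlet problem** [K, DK]. Let $B$ be a ball of radius $r$, let $q>n/m$, and let $0\le g\in L^q(B)$. For any continuous boundary data, $H_m(\rho)=g\beta^n$ has an $m$-sh solution $\rho\in C(\overline B)$. For zero boundary data,
$$0\le-\rho\le C(n,m,q)\,r^2\Big(r^{-2n}\int_Bg^q\Big)^{1/(mq)}.$$
If $g$ is a positive constant and the boundary data are smooth, then $\rho$ is smooth [CKNS, Li].

**(T4) Differentiability in the mean** [ABC]; see also [CZ]. Let $\mu$ be a finite measure on $\mathbb R^N$, and let the kernel $\mathcal K$ be smooth off the origin and homogeneous of degree $1-N$. Then for a.e. $x$ there is an affine function $\ell$ with $\int_{B_r(x)}|\mathcal K*\mu-\ell|=o(r^{N+1})$.

**(T5) Whitney extension** [St, Ch. VI]. Let $F$ be compact, and let $\ell_x$, $x\in F$, be affine functions with bounded coefficients such that
$$|\ell_x(x)-\ell_y(x)|+|x-y|\,|\nabla\ell_x-\nabla\ell_y|\le C|x-y|^2\qquad(x,y\in F).$$
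Then some function with globally Lipschitz gradient has first-order Taylor polynomial $\ell_x$ at each $x\in F$.

Also, with $d=\operatorname{dist}(\cdot,F)$, there is a *regularized distance* $\delta$, smooth off $F$, satisfying $d\le\delta\le Cd$, $|\nabla\delta|\le C$ and $|D^2\delta|\le C/d$. These bounds imply that $\delta^2$ has globally Lipschitz gradient.

**(T6) Savin's theorem** [Sa]. Let $\mathcal F$ be a continuous nondecreasing function on real symmetric matrices with $\mathcal F(0)=0$. Suppose that on $\{|X|\le\delta_0\}$ it is uniformly elliptic and bounded in $C^2$. There are $c,\alpha_0>0$, depending only on these data and the dimension, such that every solution of $\mathcal F(D^2w)=0$ in $B_1$ with $|w|\le c$ satisfies $\|w\|_{C^{2,\alpha_0}(B_{1/2})}\le\delta_0$.

## 3. The expansion in the mean

In [CT] the whole real Hessian is a measure. Here we use only the Laplacian, together with (T4).

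**Lemma 1.** *Let $u$ be continuous and subharmonic in $\Omega$. For a.e. $x$ there is a polynomial $P_x$ of degree at most two such that $P_x(x)=u(x)$ and*
$$\int_{B_r(x)}|u-P_x|=o(r^{2n+2}),\qquad \sup_{B_r(x)}(u-P_x)\le o(r^2). \tag{1}$$

*Proof.* Locally, $\nabla u$ differs by a smooth field from the gradient of the Newtonian potential of a finite measure. By (T4), for a.e. $x$ there are a vector $b$ and a matrix $X$ with
$$\int_{B_r(x)}|\nabla u(z)-b-X(z-x)|=o(r^{2n+1}).$$
The gradient fields $z\mapsto(\nabla u(x+rz)-b)/r$ converge to $Xz$ in $L^1(B_1)$, so $X$ is symmetric. Put
$$P_x(z)=u(x)+b\cdot(z-x)+\tfrac12X(z-x)\cdot(z-x),\qquad w=u-P_x .$$

Let $w_r$ be the mean of $w$ on $B_r(x)$. Poincaré's inequality gives $\int_{B_r(x)}|w-w_r|=o(r^{2n+2})$, and hence $w_r-w_{r/2}=o(r^2)$. Since $w_r\to w(x)=0$, summing over dyadic radii gives $w_r=o(r^2)$. This proves the first assertion.

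For $y\in B_r(x)$, the function $w+|X||z-y|^2$ is subharmonic. For $0<t<1$, the mean value inequality on $B_{tr}(y)$ gives
$$w(y)\le C(tr)^{-2n}\int_{B_{2r}(x)}|w|+|X|t^2r^2 .$$
Take the supremum in $y$, divide by $r^2$, let $r\to0$, and then let $t\to0$. ∎

By (1), the derivatives of $P_x$ at $x$ are limits of derivatives of mollifications of $u$. So $P_x$ depends measurably on $x$, and the sets defined from it below are measurable.

**Lemma 2.** *Let $u$ be as in Lemma 1 and let $\varphi\in C^{1,1}_{\rm loc}(\Omega)$. At a.e. $x\in\{u=\varphi\}$ we have $\varphi(z)=P_x(z)+o(|z-x|^2)$. If also $\varphi\le u$ in $\Omega$, then $u$ is twice differentiable a.e. on $\{u=\varphi\}$.*

*Proof.* Let $x$ be a density point of $E=\{u=\varphi\}$ at which (1) holds and $\varphi$ has a second-order Taylor polynomial $Q$. Almost every point of $E$ is of this kind. Put $N_r=\sup_{B_r(x)}|P_x-Q|$. Equivalence of norms on quadratic polynomials gives
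$$N_r\le Cr^{-2n}\Big(\int_{B_r(x)\cap E}|P_x-Q|+|B_r(x)\setminus E|\,N_r\Big)=o(r^2)+o(1)N_r .$$
Thus $P_x=Q$. If $\varphi\le u$, then $u\ge P_x-o(|z-x|^2)$, and (1) supplies the opposite inequality. ∎

## 4. Three lemmas

Fix a finite $p>n/m$. In this section and the next, all constants may depend on $n,m,p$.

The first lemma replaces the Hölder estimate of [CT].

**Lemma 3 (a dip has volume).** *For $a,\Lambda>0$ there is $\kappa(a,\Lambda)>0$ with the following property. Let $D$ be an open subset of a ball $B$ of radius $r$, and let $w,\psi\in C(\overline D)$ be $m$-sh in $D$. Suppose that*
$$\psi\le w\ \text{ on }\partial D,\qquad \sup_D(\psi-w)\ge ar^2,$$
*and that $H_m(w)\le g\beta^n$ in $D$, where $g\ge0$ and $\int_Dg^p\le\Lambda r^{2n}$. Then*
$$|D\cap\{g>0\}|\ge\kappa(a,\Lambda)\,r^{2n}.$$

*Proof.* Fix $q\in(n/m,p)$. Solve $H_m(\rho)=g\mathbf 1_D\beta^n$ in $B$ with $\rho=0$ on $\partial B$. Then $H_m(\psi+\rho)\ge H_m(w)$ in $D$ and $\psi+\rho\le w$ on $\partial D$. By (T2), $\psi-w\le-\rho$ in $D$. By (T3) and Hölder's inequality,
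$$a^{mq}\le Cr^{-2n}\int_Dg^q\le C\Lambda^{q/p}\big(r^{-2n}|D\cap\{g>0\}|\big)^{1-q/p}.\qquad∎$$

The second lemma separates $u$ from solutions of the homogeneous equation. It needs no bound on the oscillation of $u$.

**Lemma 4.** *For $M>0$ there is $\gamma(M)>0$ with the following property. Let $u,h\in C(\overline B_r)$ be $m$-sh in $B_r$, with $H_m(h)=0$. Suppose that*
$$\int_{B_r}(dd^cu)^j\wedge\beta^{n-j}\le Mr^{2n}\quad(0\le j<m),\qquad \int_{B_{r/2}}H_m(u)\ge M^{-1}r^{2n}.$$
*Then $\sup_{B_r}|h-u|\ge\gamma(M)r^2$.*

*Proof.* By the scaling $u\mapsto r^{-2}u(r\,\cdot)$, assume $r=1$. We may also assume $\varepsilon:=\sup|h-u|\le1$. For $i+j\le m$ put
$$\nu_{i,j}=(dd^cu)^i\wedge(dd^ch)^j\wedge\beta^{n-i-j}.$$
Let $i+j\le m-1$ and $\chi\in C_c^\infty(B_1)$. Integration by parts and the positivity in (T1) give
$$\begin{aligned}
\Big|\int\chi\,d\nu_{i,j+1}-\int\chi\,d\nu_{i+1,j}\Big|
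&=\Big|\int(h-u)\,dd^c\chi\wedge(dd^cu)^i\wedge(dd^ch)^j\wedge\beta^{n-i-j-1}\Big|\\
&\le C\varepsilon\|\chi\|_{C^2}\,\nu_{i,j}(\operatorname{supp}\chi).
\end{aligned}\tag{2}$$
The hypothesis bounds $\nu_{i,0}(B_1)$ for $i\le m-1$. Induction on $j$, using (2) with cutoff functions, gives $\nu_{i,j}(K)\le C(K)M$ for every compact $K\subset B_1$ and all $i+j\le m-1$.

Now fix $\chi\ge0$ with $\chi=1$ on $B_{1/2}$, and sum (2) over $i+j=m-1$. Since $\nu_{0,m}=0$,
$$M^{-1}\le\int\chi\,d\nu_{m,0}-\int\chi\,d\nu_{0,m}\le C\varepsilon M.\qquad∎$$

The third lemma produces a large contact set. The proof uses the second-difference argument of [BT] and the concentration of the Hessian measure of an envelope on its contact set; compare [Be, GL]. The $C^{1,1}$ norm of the function produced depends on the modulus of continuity of $h$, but the lower bound on the contact set does not.

**Lemma 5.** *For $a,L>0$ there is $\kappa'(a,L)>0$ with the following property. Let $B=B_r(0)$, and let $V\in C^{1,1}_{\rm loc}(\mathbb C^n)$ satisfy $|D^2V|\le L$. Let $h\in C(\overline B)$ be $m$-sh in $B$, with*
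$$h\le V\ \text{ on }\partial B,\qquad \max_{\overline B}(h-V)\ge2ar^2 .$$
*Then there is an $m$-sh function $W\in C^{1,1}_{\rm loc}(\mathbb C^n)$ such that*
$$W\le\min(h,V)\ \text{ on }\overline B,\qquad |B\cap\{W=V\}|\ge\kappa'(a,L)\,r^{2n}.$$

*Proof.* **The obstacle.** Since $h$ is uniformly continuous, we can dilate it, mollify, and subtract a constant. This gives $R\in(r,2r)$ and a smooth $m$-sh function $h_1$ near $\overline B_R$ with
$$h-ar^2\le h_1<h\quad\text{on }\overline B .$$
Fix $R'\in(r,R)$ and put $b=K(|z|^2-R'^2)$. Take $K>0$ so large that $b<\min(h_1,V)-1$ on $\overline B$ and $b>h_1+1$ near $\partial B_R$.

Choose a smooth convex function $\widetilde\max(s,t)\ge\max(s,t)$ that is nondecreasing in each variable and equals $\max(s,t)$ when $|s-t|\ge1$. Define $h_2=\widetilde\max(h_1,b)$ in $B_R$ and $h_2=b$ elsewhere. Then $h_2$ is smooth and $m$-sh on $\mathbb C^n$, with bounded real Hessian. Moreover $h_2\ge b$, and $h_2=h_1$ on $\overline B$. Set
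$$G=\min(h_2,V)\ \text{ on }\overline B,\qquad G=h_2\ \text{ off }\overline B .$$
Then $b\le G\le h_2$. Since $h_2<V$ near $\partial B$, the function $G$ agrees near each point with $h_2$ or with $\min(h_2,V)$. Hence $G-\frac12L'|z|^2$ is locally concave, and so concave, for some finite $L'$. Thus
$$G(z+e)+G(z-e)\le2G(z)+L'|e|^2\qquad(z,e\in\mathbb C^n).$$

**The envelope.** Let $W$ be the supremum of all $m$-sh functions on $\mathbb C^n$ that lie below $G$. Its upper semicontinuous regularization is one of these functions. So $W$ is $m$-sh and $b\le W\le G$.

For each $e$, the function $\frac12\big(W(\cdot+e)+W(\cdot-e)-L'|e|^2\big)$ is $m$-sh and lies below $G$, hence below $W$. The mollifications of $W$ therefore satisfy $D^2W_\epsilon\le L'I$. As $\Delta W_\epsilon\ge0$, we get $|D^2W_\epsilon|\le2nL'$. Hence $W\in C^{1,1}_{\rm loc}$.

Next, $H_m(W)=0$ on $\{W<G\}$. Indeed, each point of this set is the centre of a ball $B'$ with $\max_{\overline{B'}}W<\min_{\overline{B'}}G$. In $B'$, replace $W$ by the solution of $H_m=0$ with the same boundary values. The new function is at least $W$, is $m$-sh, and lies below $G$. So it equals $W$.

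**The contact set.** Put $E=B\cap\{W=V\}$ and $D=\{W<h_2\}$. Then $D\subset B_R$, $W=h_2$ on $\partial D$, and $D\cap\{W=G\}\subset E$. Since $D^2W=D^2V$ a.e. on $E$,
$$H_m(W)\le CL^m\mathbf 1_E\,\beta^n\quad\text{in }D .$$
Also $\sup_D(h_2-W)\ge\max_{\overline B}(h_1-V)\ge ar^2$. Lemma 3, applied in $B_{2r}$ with $w=W$, $\psi=h_2$ and $g=CL^m\mathbf 1_E$, gives $|E|\ge\kappa'(a,L)r^{2n}$. ∎

## 5. Proof of Theorem B

Let $Z$ be the set of points of $\{f>0\}$ where $u$ is not twice differentiable. Suppose that $|Z|>0$.

**Step 1: uniform bounds on a compact set.** Apply Lemma 1. Apply also the Lebesgue differentiation theorem to $f$, to $f^p$, and to the Radon measures $(dd^cu)^j\wedge\beta^{n-j}$. At a.e. $x\in Z$, the bounds below hold for some $M$ and $r_0$ depending on $x$.

By countable additivity and inner regularity, there are therefore constants $M,r_0>0$ and a compact set $F\subset Z$ with
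$$|F|>0,\qquad \operatorname{diam}F\le r_0/2,\qquad \operatorname{dist}(F,\partial\Omega)>r_0,$$
such that for all $x\in F$ the expansion (1) holds and, for all $0<r\le r_0$,
$$|\nabla P_x(x)|+|D^2P_x|\le M,\qquad\int_{B_r(x)}|u-P_x|\le Mr^{2n+2},\tag{3}$$
$$\int_{B_r(x)}f^p\le Mr^{2n},\qquad\int_{B_{r/2}(x)}f\ge M^{-1}r^{2n},\tag{4}$$
$$\int_{B_r(x)}(dd^cu)^j\wedge\beta^{n-j}\le Mr^{2n}\qquad(0\le j<m).\tag{5}$$

Let $\ell_x$ be the first-order Taylor polynomial of $P_x$ at $x$. By (3), $\int_{B_r(x)}|u-\ell_x|\le CMr^{2n+2}$. For distinct $x,y\in F$ and $t=|x-y|$, we have $B_t(x)\subset B_{2t}(y)$, so
$$\int_{B_t(x)}|\ell_x-\ell_y|\le CMt^{2n+2}.$$
By equivalence of norms on affine functions, the hypothesis of (T5) holds. Let $v_0$ be the resulting extension. Then $v_0=u$ on $F$ and $|v_0(z)-\ell_x(z)|\le C|z-x|^2$. Hence, for some constant $M_1$,
$$\int_{B_r(x)}|u-v_0|\le M_1r^{2n+2}\qquad(x\in F,\ 0<r\le r_0).\tag{6}$$

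**Step 2: lowering $v_0$ away from $F$.** Define, in this order,
$$a=\frac{\gamma(M)}8,\qquad\kappa_0=\kappa(a,3^{2n}M),\qquad A=a+1+\frac{3^{2n+2}M_1}{\kappa_0}.$$
With $\delta$ the regularized distance to $F$, put
$$v=v_0-A\delta^2,\qquad L=\|D^2v\|_\infty+2a,\qquad\kappa_1=\kappa'(a,L).$$
Then $v$ has Lipschitz gradient and $v=u$ on $F$.

By Lemmas 1 and 2, at a.e. $x\in F$ we have $u(z)\le v(z)+o(|z-x|^2)$. Choose such a point that is also a density point of $F$, and make it the origin. Fix $r\le r_0/2$ so small that $B=B_r(0)$ satisfies
$$u\le v+ar^2\ \text{ on }\partial B,\qquad|B\setminus F|<\min(\kappa_0,\kappa_1)\,r^{2n}.\tag{7}$$

**Step 3: construction of the barrier.** Let $h\in C(\overline B)$ solve $H_m(h)=0$ with $h=u$ on $\partial B$. By (T2), $h\ge u$. By (4), (5) and Lemma 4, $\max(h-u)\ge8ar^2$.

Apply Lemma 3 with $w=u$ and $\psi=h-4ar^2$ on the set $\{z\in B:h-u>4ar^2\}$. This set has measure at least $\kappa_0r^{2n}$, so by (7) it meets $F$. Since $u=v$ on $F$,
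$$\max_{\overline B}(h-v)>4ar^2 .$$

Together with (7), this shows that Lemma 5 applies to the function $h-ar^2$ and the obstacle $V=v+a(r^2-|z|^2)$. Let $W$ be the function it provides, and put
$$\varphi=W-a(r^2-|z|^2).$$
Then $\varphi\in C^{1,1}_{\rm loc}$, the function $\varphi-a|z|^2$ is $m$-sh, and
$$\varphi\le v\ \text{ on }\overline B,\qquad\varphi\le u-ar^2\ \text{ on }\partial B.\tag{8}$$
Moreover $|B\cap\{\varphi=v\}|\ge\kappa_1r^{2n}$. By (7),
$$|B\cap F\cap\{\varphi=u\}|>0.\tag{9}$$

**Step 4: $\varphi\le u$ in $B$.** Suppose that $\tau=\max_{\overline B}(\varphi-u)>0$, attained at $y$. By (8), $y\in B$ and $y\notin F$. Put $s=\frac12\operatorname{dist}(y,F)$. Since $0\in F$, we have $0<s<r/2$. Choose $x\in F$ with $|x-y|=2s$, and define
$$\psi(z)=\varphi(z)-\tau+a(s^2-|z-y|^2),\qquad D=\{z\in B:u(z)<\psi(z)\}.$$

We check the hypotheses of Lemma 3 at scale $s$.

* The function $\psi$ differs from $W$ by an affine function, so it is $m$-sh.
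* Since $\varphi-\tau\le u$ in $B$, we have $D\subset B_s(y)\subset B_{3s}(x)$.
* By (8), $\psi<u$ on $\partial B$. Hence $\psi=u$ on $\partial D$.
* We have $(\psi-u)(y)=as^2$.
* By (4) at $x$, $\int_Df^p\le3^{2n}Ms^{2n}$.

Therefore $|D|\ge\kappa_0s^{2n}$.

On $D$ we have $\delta\ge\operatorname{dist}(\cdot,F)\ge s$. By (8), it follows that
$$u<\psi\le v+as^2\le v_0-(A-a)s^2\quad\text{on }D .$$
Integrating over $D$ and using (6) at $x$ gives
$$(A-a)\kappa_0s^{2n+2}\le\int_{B_{3s}(x)}|u-v_0|\le3^{2n+2}M_1s^{2n+2}.$$
This contradicts the choice of $A$.

**Step 5: conclusion.** By Step 4 and Lemma 2, $u$ is twice differentiable a.e. on $B\cap\{\varphi=u\}$. By (9), it is then twice differentiable at some point of $F\subset Z$. This is a contradiction, so $|Z|=0$.

Finally, let $u$ be twice differentiable at a Lebesgue point $x$ of $f$. Let $P$ be its Taylor polynomial there, with affine part $\ell$. As $t\to0$, the functions $t^{-2}(u-\ell)(x+tz)$ converge locally uniformly to $(P-\ell)(x+z)$. Their densities $f(x+tz)$ converge to $f(x)$ in $L^1_{\rm loc}$. By (T1),
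$$P\text{ is $m$-sh}\quad\text{and}\quad\sigma_m(P_{j\bar k})=f(x).\tag{10}$$
This proves Theorem B. ∎

## 6. Proof of Theorem A

The density $f(z,u(z))$ is continuous and positive, so $|\Sigma|=0$ by Theorem B. It remains to show that $u$ is $C^{2,\alpha}$ near each point where it is twice differentiable. Then $\Sigma$ is closed, and Schauder theory gives smoothness off $\Sigma$ when $f$ is smooth.

This step combines Savin's theorem with Caffarelli's perturbation method in a known way; compare [ASS, SY, F]. We include the details.

For a real symmetric matrix $X=D^2Q$, with $Q$ quadratic, put $S(X)=\sigma_m(Q_{j\bar k})$ if $Q$ is $m$-sh and $S(X)=0$ otherwise. The function $S$ is continuous and nondecreasing. On $\{S>0\}$ it is smooth and locally uniformly elliptic.

**Lemma 6.** *Let $S(X_0)>0$. There are $\eta_0>0$ and $C_0\ge1$ with the following property. Let $Q$ be quadratic with $|D^2Q-X_0|\le\eta_0$. Let $h$ be smooth in $B_1$, with $S(D^2h)=S(D^2Q)$ and $|h-Q|\le\eta_0$. Then*
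$$\|h-Q\|_{C^3(B_{1/4})}\le C_0\|h-Q\|_{L^\infty(B_1)}.$$

*Proof.* Apply (T6) to $w=h-Q$ and $\mathcal F(X)=S(D^2Q+X)-S(D^2Q)$. If $\eta_0$ is small, then on $B_{1/2}$ the Hessian $D^2h$ stays in a small ball about $X_0$ and has a uniform Hölder bound. Differentiating the equation and applying Schauder estimates bounds $w$ in $C^4(B_{3/8})$.

Now $w$ solves $a^{ij}w_{ij}=0$, where
$$a^{ij}=\int_0^1\frac{\partial S}{\partial X_{ij}}(D^2Q+tD^2w)\,dt .$$
These coefficients are uniformly elliptic and bounded in $C^2(B_{3/8})$. The linear Schauder estimate gives the claim. ∎

**Lemma 7.** *Let $u\in C(\overline B_r)$ be $m$-sh with $H_m(u)=g\beta^n$. Suppose that $|g^{1/m}-c^{1/m}|\le\varepsilon$, where $c$ is a constant and $0<\varepsilon<c^{1/m}$. Then there is a smooth $h$ with $S(D^2h)=c$ and $|u-h|\le2\varepsilon r^2$ in $B_r$.*

*Proof.* Choose smooth boundary data within $\varepsilon r^2$ of $u$. By (T3) there are smooth $m$-sh functions $h_-,h,h_+$ with these data for which $\sigma_m^{1/m}$ equals $c^{1/m}-\varepsilon$, $c^{1/m}$ and $c^{1/m}+\varepsilon$ respectively. By (T2),
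$$h_+-\varepsilon r^2\le u\le h_-+\varepsilon r^2 .$$
By superadditivity of $\sigma_m^{1/m}$ and (T2),
$$h+\varepsilon(|z|^2-r^2)\le h_+,\qquad h_-+\varepsilon(|z|^2-r^2)\le h .$$
These inequalities give the claim. ∎

Let $u$ be twice differentiable at $x_0$, with Taylor polynomial $P$, and put $X_0=D^2P$. By (10), $S(X_0)=f(x_0,u(x_0))>0$. Take $\eta_0,C_0$ from Lemma 6. Choose $\theta\in(0,\frac14]$ and then $\eta>0$ such that
$$4C_0\theta^{1-\alpha}\le1,\qquad\frac{4C_0\eta}{1-\theta^\alpha}\le\eta_0 .$$

We claim that the following holds if $r$ is small enough. Let $y\in B_r(x_0)$, and put $c_y=f(y,u(y))$ and $r_k=\theta^kr$. Then there are quadratic polynomials $Q_k$, $k\ge0$, with $S(D^2Q_k)=c_y$ and
$$|u-Q_k|\le\eta\,\theta^{k\alpha}r_k^2\quad\text{on }B_{r_k}(y),\tag{11}$$
$$|D^j(Q_{k+1}-Q_k)(y)|\le2C_0\eta\,\theta^{k\alpha}r_k^{2-j}\qquad(j=0,1,2).\tag{12}$$

To start, take $Q_0=P+t_y|z-y|^2$, with $t_y$ chosen so that $S(D^2Q_0)=c_y$. Then $t_y\to0$ as $y\to x_0$. So for small $r$, (11) holds with $k=0$, and $|D^2Q_0-X_0|\le\eta_0/2$.

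Suppose that $Q_0,\dots,Q_k$ have been constructed. Summing (12) gives $|D^2Q_k-X_0|\le\eta_0$ and $|\nabla Q_k(y)|\le C$. Here and below, $C$ is independent of $y$, $k$ and small $r$. By (11), $|u-u(y)|\le Cr_k$ on $B_{r_k}(y)$. Hence on that ball
$$|f(z,u(z))^{1/m}-c_y^{1/m}|\le Cr_k^\alpha .$$
If $r$ is small, Lemma 7 gives a smooth $h$ on $B_{r_k}(y)$ with $S(D^2h)=c_y$ and
$$|u-h|\le Cr^\alpha\theta^{k\alpha}r_k^2\le\tfrac12\eta\,\theta^{(k+1)\alpha}r_{k+1}^2 .$$
In particular $|h-Q_k|\le2\eta\theta^{k\alpha}r_k^2$, so Lemma 6 applies after rescaling. Let $Q_{k+1}$ be the second-order Taylor polynomial of $h$ at $y$. Then $S(D^2Q_{k+1})=c_y$ and (12) holds. On $B_{r_{k+1}}(y)$,
$$|h-Q_{k+1}|\le2C_0\eta\,\theta^{k\alpha}\theta^3r_k^2\le\tfrac12\eta\,\theta^{(k+1)\alpha}r_{k+1}^2 .$$
This gives (11) for $k+1$ and proves the claim.

By (11) and (12), the $Q_k$ converge to a quadratic polynomial $Q^y$ with
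$$|u(z)-Q^y(z)|\le C'|z-y|^{2+\alpha}\quad\text{on }B_r(y).$$
Both $C'$ and the coefficients of $Q^y$ are bounded independently of $y\in B_r(x_0)$. By Campanato's characterization of Hölder spaces, $u$ is $C^{2,\alpha}$ near $x_0$. This proves Theorem A. ∎

## 7. The hypotheses are needed

In this section $m=n$.

**Continuity.** The locally bounded solution in [WW2] is discontinuous almost everywhere. So continuity cannot be replaced by local boundedness in either theorem.

**Positivity and the exponent.** Let $\mathbb D$ be the unit disc, and put $\mathcal G_k=\mathbb D\cap2^{-k}(\mathbb Z+i\mathbb Z)$. Define
$$w(\zeta)=\sum_{k\ge1}8^{-k}\sum_{\xi\in\mathcal G_k}\log\big(|\zeta-\xi|^2+4^{-k}e^{-4^k}\big),\qquad\zeta\in\mathbb D .$$
The inner sum has $O(4^k)$ terms. At most one has $|\zeta-\xi|<2^{-k-1}$, and that term is $O(4^k)$. Each of the others is $O(k)$. So the series converges uniformly, and $w$ is continuous and subharmonic. The Laplacian of each logarithm is a positive function with integral $4\pi$ over $\mathbb C$, so $\Delta w\in L^1(\mathbb D)$.

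Fix $\zeta_0\in\mathbb D$, take $k$ large, and let $\xi\in\mathcal G_k$ be nearest to $\zeta_0$. Every term of the series is subharmonic. Hence the mean of $w$ on the circle $|\zeta-\xi|=2^{-k}$ exceeds $w(\xi)$ by at least
$$8^{-k}\log(1+e^{4^k})\ge2^{-k}.$$
If $w$ were twice differentiable at $\zeta_0$, this excess would be $O(4^{-k})$. So $w$ is nowhere twice differentiable.

The continuous plurisubharmonic functions $w(z_1)$ and $w(z_1)+|z|^2$ are therefore nowhere twice differentiable. The first has Monge–Ampère density $0$. The second has density $1+\frac14\Delta w(z_1)\ge1$, which lies in $L^1_{\rm loc}$. Thus Theorem B fails on $\{f=0\}$ and for $p=1$.

**Dimension of the singular set.** Mooney's real examples [M], regarded as functions of $\operatorname{Re}z$, show that for $n\ge3$ the Hausdorff dimension of $\Sigma$ can be arbitrarily close to $2n-1$. We do not determine the optimal dimension bound.
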